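\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\frakd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
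\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defi}[equation]{Definition}
\numberwithin{equation}{section}

\title{Sup-norms of Hecke--Maass forms over varying number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a power saving in the volume for the sup-norm of Hecke--Maass forms on compact congruence quotients of products of hyperbolic planes and $3$-spaces. The number field, the quaternion algebra and the congruence subgroup may all vary, and only the degree of the field is fixed. For noncompact quotients we obtain such a saving on the thick part, and for Bianchi groups of growing discriminant and arbitrary class number we obtain it everywhere.
\end{abstract}

\maketitle

\section{Introduction}
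Let $X$ be a compact hyperbolic manifold of dimension $d$ whose injectivity radius is bounded from below, and let $f$ be a Laplace eigenfunction on $X$ with eigenvalue $\lambda$. Local analysis gives
\begin{equation}\label{eq:local}
\|f\|_\infty\ll(1+\lambda)^{\frac{d-1}{4}}\|f\|_2,
\end{equation}
where $\|f\|_2$ is taken with respect to the Riemannian measure. The \emph{sup-norm problem} asks for a power saving over \eqref{eq:local} when $X$ is arithmetic and $f$ is a Hecke eigenfunction. Iwaniec and Sarnak \cite{IS} obtained a saving in $\lambda$ for arithmetic surfaces. In the \emph{volume aspect} one lets $X$ vary and asks for an additional factor $\Vol(X)^{-\delta}$.

The first bound of this kind is due to Blomer and Holowinsky \cite{BH}, for newforms of squarefree level. Over $\Q$ it has been sharpened, and extended to quaternion algebras, by Harcos and Templier \cite{HT}, Saha \cite{Saha}, and Khayutin, Nelson and Steiner \cite{KNS}, among others. Over number fields, Blomer and Michel \cite{BM} treated definite quaternion algebras, and Blomer, Harcos and Mili\'cevi\'c \cite{BHM} treated $\GL_2$ over $\Q(i)$. Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM} and Assing \cite{Assing} treated $\GL_2$ over a general number field.

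All of these works fix the base field. The volume, however, also grows with the discriminant of that field, as the Bianchi orbifolds $\PSL_2(\calO_F)\backslash\h^3$ already show. To our knowledge no power saving was known in this direction. We prove one that holds for all congruence quotients of a given degree at once.

Let $F$ be a number field and $B$ a quaternion algebra over $F$ that is not totally definite. A congruence subgroup $\Gamma$ of the norm one group $B^1$ gives a quotient $X=\Gamma\backslash(\h^2)^{r}\times(\h^3)^{s}$ of finite volume. By a \emph{Hecke--Maass form} on $X$ we mean a square-integrable joint eigenfunction of the Laplacians of the factors and of the Hecke operators of Section~\ref{sec:arith}. If $\lambda_v$ are its Laplace eigenvalues, we put
\[
\beta(f)=\prod_{v\text{ real}}(1+\lambda_v)^{1/4}\prod_{v\text{ complex}}(1+\lambda_v)^{1/2}.
\]
For a single factor this is the quantity in \eqref{eq:local}. We also put
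\[
m(x)=\#\{\gamma\in\Gamma:\dist(\gamma x,x)\le1\},
\]
which is bounded on the thick part of $X$.

\begin{thm}\label{thm:main}
For every $n\ge1$ there are constants $\delta,A,C>0$ with the following property. Let $F$ be any number field of degree $n$, let $B$, $\Gamma$ and $X$ be as above, and let $f$ be a Hecke--Maass form on $X$.
\begin{enumerate}
\item If $X$ is compact, then
\[\|f\|_\infty\le C\beta(f)\Vol(X)^{-\delta}\|f\|_2.\]
\item If $X$ is noncompact and $f$ is cuspidal, then for every $x\in X$,
\[|f(x)|\le C\beta(f)^A\,m(x)^{1/2}\Vol(X)^{-\delta}\|f\|_2.\]
\end{enumerate}
\end{thm}

There is no condition on the shape of $\Gamma$, and $f$ need not be a newform. We have not computed $\delta$, and our argument does not make it independent of $n$.

For Bianchi groups we can remove the factor $m(x)$. Here we consider restrictions to $\PSL_2(\calO_F)\backslash\h^3$ of spherical adelic Hecke eigenforms on $\GL_2$ whose central character is a class group character. By a theorem of Kim and Lee \cite[Theorem 2]{KL}, these span the even Maass cusp forms also when the class number exceeds one.

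\begin{thm}\label{thm:bianchi}
There are absolute constants $\delta,A,C>0$ such that the following holds. Let $F$ be an imaginary quadratic field of discriminant $-D$, and let $f$ be the restriction to $\PSL_2(\calO_F)\backslash\h^3$ of a spherical cuspidal adelic Hecke eigenform. Then
\[\|f\|_\infty\le C\beta(f)^AD^{-\delta}\|f\|_2.\]
\end{thm}

Bounds for sup-norms are usually proved by amplification. One writes $f(x)$ as a combination of the values of $f$ at the Hecke neighbours of $x$, and then counts the neighbours that come back close to $x$. A principle going back to Bourgain and Lindenstrauss \cite{BL}, and developed by Silberman and Venkatesh \cite{SV}, says that the rational matrices responsible for very close returns lie in a proper algebraic subgroup. We prove a version of it in which large volume replaces closeness (Proposition~\ref{prop:returns}). The proof is a quantitative open image argument in the manner of Ribet \cite{Ribet}. For a fixed group, related results are due to Finis and Lapid \cite{FL}.

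When the field varies, this principle is not enough, because the subgroup may be a form of $\SL_2$ over a subfield. Suppose for instance that $F$ is imaginary quadratic, that $x$ lies on the modular surface inside $X$, and that $p$ is inert. The Hecke operator at $p$ has degree about $p^4$, and $\SL_2(\Q)$ produces about $p^2$ returns. This is exactly the number at which the usual count stops giving a saving. Shem-Tov and Silberman \cite{SS} met the same obstruction in their work on quantum unique ergodicity, and overcame it for limit measures on a fixed quotient by an induction on the dimension of the orbit.

We deal with it by giving up the radial symmetry of the amplifier. The subgroup preserves a sparse subtree of the Bruhat--Tits tree, and the eigenvalue equation recovers $f(x)$ from the branches that point away from this subtree. For such amplifiers the cross terms between different primes vanish identically, so we need no information on how small primes split in $F$. In the compact case the argument does not involve the Laplacian, and it gives the following statement, from which Theorem~\ref{thm:main}(1) is deduced.

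\begin{thm}\label{thm:mass}
For every $n\geq1$ there are $\delta,C>0$ such that, if $F$ has degree $n$ and $X$ is compact, then every Hecke eigenfunction $f\in L^2(X)$ and every ball $U\subset X$ of radius one satisfy
\[\int_U|f|^2\le C\Vol(X)^{-2\delta}\int_X|f|^2.\]
\end{thm}

Section~\ref{sec:arith} fixes notation and collects facts on congruence subgroups. In Section~\ref{sec:returns} we describe the group generated by the Hecke returns. The amplifiers are constructed and estimated in Section~\ref{sec:amp}. Section~\ref{sec:L} contains two bounds for $L$-functions that are needed only for Theorem~\ref{thm:bianchi}, and the three theorems are proved in Section~\ref{sec:proofs}.

\section{Congruence quotients}\label{sec:arith}
Throughout, implied constants and the letter $C$ depend only on $n=[F:\Q]$, and on $\epsilon$ where it appears. The value of $C$ may change from line to line. We write $D$ for the absolute value of the discriminant of $F$, $\frakd$ for its different, and $\A=F_\infty\times\A_{\mathrm{fin}}$ for its ring of adeles. We write $\F_\frakp$ for the residue field at $\frakp$, and $D_B$ for the product of the norms of the primes that ramify in $B$.

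Let $G=B^1$, so that $G_\infty=G(F_\infty)$ is a product of copies of $\SL_2(\R)$, $\SL_2(\C)$ and $\mathrm{SU}(2)$. We fix a Haar measure on each of these three groups. For $g\in G_\infty$ let $\|g\|$ be the largest operator norm of a component of $g$. On $(\h^2)^r\times(\h^3)^s$ we use the maximum of the distances in the factors.

We have $\Gamma=G(F)\cap K$ for a compact open subgroup $K\subset G(\A_{\mathrm{fin}})$, to which we give volume one. By strong approximation,
\[\Gamma\backslash G_\infty=G(F)\backslash G(\A)/K,\]
and we regard functions on $X$ as functions on this space. Its volume $V$ satisfies $V\asymp\Vol(X)$.

Choose a maximal order $\calR\subset B$ such that $K$ lies in
\[K^+=\prod_pK_p^+,\qquad K_p^+=\prod_{\frakp\mid p}\calR_\frakp^1,\]
and put $I=[K^+:K]$. The volume formula for maximal orders \cite{Borel} gives
\begin{equation}\label{eq:volume}
V\asymp I\,D^{3/2}\prod_{\frakp\text{ ramified in }B}(N\frakp-1).
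\end{equation}
In particular $I$, $D$ and $D_B$ are all $O(V^2)$. We write $H_p$ for the projection of $K$ to $K_p^+$.

We shall use two facts from group theory. The first is Dickson's theorem \cite[II.8.27]{Huppert}. It says that a subgroup of $\PSL_2$ over a finite field lies in a Borel subgroup, or is cyclic or dihedral, or is one of $A_4,S_4,A_5$, or is conjugate to $\PSL_2$ or $\PGL_2$ over a subfield. The second is \cite[Theorem 2.1]{Ribet}, combined with the perfectness of $\SL_2(\F_\frakp)$.

\begin{lem}\label{lem:ribet}
If $p\nmid30DD_B$, then no proper closed subgroup of $K_p^+$ maps onto $\prod_{\frakp\mid p}\PSL_2(\F_\frakp)$.
\end{lem}

\begin{defi}
A rational prime $p$ is \emph{good} if $p\nmid30DD_B$ and $K_p^+\subset K$.
\end{defi}

\begin{lem}\label{lem:good}
If $p\nmid30DD_B$ and $H_p=K_p^+$, then $p$ is good. All but $O(\log(2+V))$ primes are good.
\end{lem}
\begin{proof}
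The group $K\cap K_p^+$ is normal in $H_p=K_p^+$. By Goursat's lemma, $K_p^+/(K\cap K_p^+)$ is a quotient of a subgroup of $\prod_{\ell\ne p}K_\ell^+$. If it is nontrivial, then by Lemma~\ref{lem:ribet} it maps onto some $\PSL_2(\F_\frakp)$ with $\frakp\mid p$. By Dickson's theorem, a nonabelian simple subquotient of $K_\ell^+$ is $A_5$ or a group $\PSL_2$ in characteristic $\ell$. Since $p\ge7$, this is a contradiction. The second assertion follows from the first, from \eqref{eq:volume}, and from $\prod_p[K_p^+:H_p]\le I$.
\end{proof}

Let $\frakp$ lie above a good prime and put $q=N\frakp$. The group $G(F_\frakp)\cong\SL_2(F_\frakp)$ acts without inversions on a $(q+1)$-regular tree. The subgroup $K_\frakp=\calR_\frakp^1$ is a direct factor of $K$, and it is the stabilizer of a vertex $o_\frakp$. Thus $G(F_\frakp)/K_\frakp$ is the set of vertices at even distance from $o_\frakp$, which we call the even vertices.

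The Hecke operator $T_\frakp$ sums a function over the $q^2+q$ vertices at distance two. It is a self-adjoint operator on $L^2(\Gamma\backslash G_\infty)$, whether or not $\frakp$ is principal. A \emph{Hecke eigenfunction} is a function $f$ such that $T_\frakp f=\tau_\frakp f$ for all $\frakp$ above good primes.

Covering a ball of radius four by balls of radius $1/2$, we see that
\begin{equation}\label{eq:m4}
\#\{\gamma\in\Gamma:\dist(\gamma x,x)\le4\}\ll m(x).
\end{equation}

\begin{lem}\label{lem:unipotent}
Let $g\in G_\infty$ lie over $x$. If $m(x)>C$, then $\Gamma$ contains a unipotent element $\gamma\ne1$ with $\|g^{-1}\gamma g-1\|<1/4$. In particular, $m(x)\ll1$ if $B$ is a division algebra.
\end{lem}
\begin{proof}
For the elements $\gamma$ counted by $m(x)$, the matrices $g^{-1}\gamma g$ lie in a fixed compact set. If there are enough of them, a quotient $\gamma\neq1$ of two of them satisfies the stated inequality. Every conjugate of the algebraic integer $\tr\gamma-2$ then has modulus less than one, so $\tr\gamma=2$.
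\end{proof}

\section{Hecke returns}\label{sec:returns}
Fix $g\in G_\infty$ lying over a point $x$, and let $L\ge2$. For each good prime $p\in[L,2L]$ choose exactly one prime $\frakp\mid p$, and let $S$ be the set of chosen primes. Write $K=K^S\times\prod_{\frakp\in S}K_\frakp$.

\begin{defi}
Let $\Sigma$ be the set of $\gamma\in G(F)$ with the following properties:
\begin{itemize}
\item $\|g^{-1}\gamma g\|\le L^3$, and the finite component of $\gamma$ outside $S$ lies in $K^S$;
\item $\dist(\gamma o_\frakp,o_\frakp)\le8$ for all $\frakp\in S$, and $\gamma o_\frakp=o_\frakp$ for all but at most two $\frakp\in S$.
\end{itemize}
Let $\Delta$ be the group generated by $\Sigma$.
\end{defi}

The set $\Sigma$ is finite and symmetric, and it contains $1$. By a \emph{short word} we mean a product of at most $C$ elements of $\Sigma$. If $\gamma$ is a short word, then
\begin{equation}\label{eq:short}
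\|g^{-1}\gamma g\|\le L^C,\qquad c\gamma\in\calR\ \text{ for some integer }1\le c\le L^C.
\end{equation}
In particular, all conjugates of $\tr\gamma$ have modulus at most $L^C$. We call a nonempty subtree of the tree at $\frakp$ \emph{sparse} if all its vertices have valency at most $\sqrt{N\frakp}+1$ in the subtree. The aim of this section is the following trichotomy.

\begin{prop}\label{prop:returns}
At least one of the following holds.
\begin{enumerate}
\item[(a)] For every $\frakp\in S$, the group $\Delta$ preserves a sparse subtree at $\frakp$.
\item[(b)] $B\cong M_2(F)$, the group $\Delta$ lies in a Borel subgroup defined over $F$, and some short word is a nontrivial unipotent element.
\item[(c)] $V\le L^C$.
\end{enumerate}
\end{prop}

\subsection{Dense groups of returns}
Let $B^0$ be the space of elements of trace zero in $B$, on which $G$ acts by $\Ad$.

\begin{prop}\label{prop:dense}
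Suppose that $\Delta$ is Zariski dense in $G$ and that $\Ad(\Delta)$ spans $\End_F(B^0)$ over $\Q$. Then $V\le L^C$.
\end{prop}

We keep these hypotheses until the end of the subsection. In any finite-dimensional representation, the span of the words of length at most $j$ increases strictly with $j$ until it equals the span of $\Delta$. This is the linear form of escape from subvarieties \cite{EMO}, and we use it three times.

First, there are short words $\gamma_1,\dots,\gamma_{9n}$ such that the $\Ad(\gamma_i)$ form a $\Q$-basis of $\End_F(B^0)$. Put $\calL=\calR\cap B^0$ and $\calE=\End_{\calO_F}(\calL)$. By \eqref{eq:short}, there is an integer $1\le c\le L^C$ such that the $\Z$-span $\calE_0$ of the $c\Ad(\gamma_i)$ lies in $\calE$. With respect to the form $\Tr_{F/\Q}\tr(YZ)$, the discriminant of $\calE$ has modulus $D^9$, and that of $\calE_0$ has modulus at most $L^C$. Hence $D\le L^C$ and $[\calE:\calE_0]\le L^C$.

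Second, there are short words $\gamma_1',\dots,\gamma_4'$ that form an $F$-basis of $B$. Choose $c\le L^C$ with all $c\gamma_i'\in\calR$. The nonzero algebraic integer $\det(\tr(c^2\gamma_i'\gamma_j'))$ is divisible by every prime that ramifies in $B$. Hence $D_B\le L^C$.

Third, put $M=240\cdot((2n+1)^{8n})!$. The function $(y,z)\mapsto\tr[y^M,z^M]-2$ is a nonzero matrix coefficient of $\rho\boxtimes\rho$ for an algebraic representation $\rho$ of $G$ of bounded dimension. So there are short words $y,z$ such that the commutator $w=[y^M,z^M]$ has trace different from $2$. Choose $c\le L^C$ with $cw\in\calR$, and put
\begin{equation}\label{eq:Q}
Q=M\cdot D\cdot D_B\cdot[\calE:\calE_0]\cdot\bigl|N_{F/\Q}\bigl(c(\tr w-2)\bigr)\bigr|.
\end{equation}
This is a positive integer, and $Q\le L^C$.

\begin{lem}\label{lem:localindex}
For every prime $p$ we have $[K_p^+:H_p]\le p^{44n\ord_p(Q)}$.
\end{lem}
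\begin{proof}
If $p$ lies below a prime of $S$, then $H_p=K_p^+$. For any other $p$ we have $\Delta\subset H_p$. Put $\mu=\ord_p(Q)$, and use a subscript $p$ for tensor products with $\Z_p$. By \eqref{eq:Q},
\begin{equation}\label{eq:span}
p^\mu\calE_p\ \text{ lies in the $\Z_p$-span of }\Ad(H_p),
\end{equation}
and
\begin{equation}\label{eq:law}
w\notin1+p^{\mu+1}\calR_\frakp\quad\text{for every }\frakp\mid p.
\end{equation}

Suppose first that $\mu=0$. Then $\Ad(H_p)$ spans $\prod_{\frakp\mid p}M_3(\F_\frakp)$ over $\F_p$. Hence the image of $H_p$ in $\PSL_2(\F_\frakp)$ is not in a Borel subgroup, is not cyclic or dihedral, and is not defined over a proper subfield. By \eqref{eq:law} and $240\mid M$, it is not $A_4$, $S_4$ or $A_5$. By Dickson's theorem it is the whole group.

A proper subdirect product of nonabelian simple groups projects, on some pair of factors, to the graph of an isomorphism. Every isomorphism $\PSL_2(\F_\frakp)\to\PSL_2(\F_{\frakp'})$ is a field isomorphism followed by a conjugation. Such a graph would therefore impose a nontrivial $\F_p$-linear relation on $\Ad(H_p)$. So $H_p$ maps onto $\prod_{\frakp\mid p}\PSL_2(\F_\frakp)$, and Lemma~\ref{lem:ribet} gives $H_p=K_p^+$.

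Now suppose that $\mu\ge1$, and put $H'=H_p\cap(1+p^2\calR_p)$. We claim that for each $\frakp\mid p$, some element of $H'$ has $\frakp$-component outside $1+p^{\mu+3}\calR_\frakp$. Assume that this fails for some $\frakp$.

If $p\le2n+1$, then $[H_p:H']$ divides $M$. Thus $w\in H'$, contrary to \eqref{eq:law}.

If $p\ge2n+2$, let $t\in H_p$ topologically generate a pro-$p$ group. Then $\tr t\equiv2$ modulo every prime above $p$. Since $(t-1)^2=(\tr t-2)t$, we get $(t-1)^{2n}\in p\,\calO_{F,p}[t]$. The binomial theorem now shows that $t^p-1$ is $p(t-1)$ times a unit of $\calR_p$. Hence $t^{p^2}-1$ is $p^2(t-1)$ times a unit. So $t^{p^2}\in H'$, and our assumption gives $t_\frakp\in1+p^{\mu+1}\calR_\frakp$. Consequently the image of $H_p$ in $(\calR_\frakp/p^{\mu+1}\calR_\frakp)^\times$ has order prime to $p$. By the Schur--Zassenhaus theorem it lifts to a finite subgroup of $\calR_\frakp^1\subset\SL_2(\overline{\Q}_p)$. Such a group is cyclic, or binary dihedral, or of order dividing $240$. In each case its $M$-th powers commute, contrary to \eqref{eq:law}. This proves the claim.

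The logarithm maps $H'$ into $p^2\calL_p$. If $Y$ is the logarithm of the element given by the claim, then $\calE_pY\supset p^{\mu+3}\calL_\frakp$. The set $\log H'$ is stable under $\Ad(H_p)$. So by \eqref{eq:span} there are finitely many $Y_i\in\log H'$ whose $\Z_p$-span contains $p^k\calL_p$, where $k=2\mu+3$.

Let $t\in K_p^+\cap(1+p^j\calR_p)$ with $j\ge2k+1$. Write $\log t=\sum_ia_iY_i$ with $a_i\in p^{j-k}\Z_p$. The product $\prod_i\exp(a_iY_i)$ lies in $H_p$, and it is congruent to $t$ modulo $p^{j+1}$ because $2(j-k)\ge j+1$. By successive approximation, $H_p$ contains $K_p^+\cap(1+p^{2k+1}\calR_p)$. This subgroup has index at most $p^{4n(4\mu+7)}\le p^{44n\mu}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
By Lemmas~\ref{lem:localindex} and~\ref{lem:good}, $K$ contains $K_p^+$ for all $p\nmid Q$. We may therefore discard these factors and regard $K$ as a subgroup of $\prod_{p\mid Q}K_p^+$.

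Put $U_p=K_p^+\cap(1+p\calR_p)$. The normal subgroup $U=\prod_{p\mid Q}U_p$ has index $J\le Q^{4n}$. Since $U_p$ is a pro-$p$ group, $K\cap U=\prod_p(K\cap U_p)$. Thus $H_p/(K\cap U_p)$ is a quotient of $K/(K\cap U)$, and $[H_p\cap U_p:K\cap U_p]$ is a power of $p$ that divides $J$. The product of these indices is at most $J$. Therefore
\[
I\le J\prod_{p\mid Q}[U_p:K\cap U_p]\le J^2\prod_{p\mid Q}[K_p^+:H_p]\le Q^{52n}.
\]
The proposition follows from \eqref{eq:volume}.
\end{proof}

\subsection{Invariant subtrees}
Recall that an element of $\SL_2(F_\frakp)$ fixes a vertex if and only if its trace is integral, and that otherwise it translates along a unique axis. A finitely generated group in which every element fixes a vertex has a common fixed vertex \cite[I.6.5]{Serre}.

\begin{proof}[Proof of Proposition~\ref{prop:returns}]
By the classification of algebraic subgroups of $\SL_2$, the group $\Delta$ is virtually abelian, or is a nonabelian subgroup of a Borel subgroup over $\overline F$, or is Zariski dense.

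Suppose that $\Delta$ has an abelian normal subgroup $\Delta_0$ of finite index, and let $\frakp\in S$. If $\Delta$ fixes no vertex, then $\Delta_0$ contains a translation. All translations in $\Delta_0$ have the same axis, and $\Delta$ preserves this axis. A vertex and a line are both sparse, so (a) holds.

In the second case, the commutator of two suitable elements of $\Sigma$ is a nontrivial unipotent element of $G(F)$. Hence $B$ is split. The unique Borel subgroup containing this element is defined over $F$, so (b) holds.

Finally, let $\Delta$ be Zariski dense, and let $\mathcal A$ be the $\Q$-span of $\Ad(\Delta)$. By Burnside's theorem, $F\mathcal A=\End_F(B^0)$. Hence $\mathcal A$ has no nonzero nilpotent ideal, and its centre is a subfield $F_0$ of $F$. So $\mathcal A$ is central simple over $F_0$, and $\mathcal A\otimes_{F_0}F=\End_F(B^0)$. If $F_0=F$, then (c) holds by Proposition~\ref{prop:dense}.

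Assume that $F_0\ne F$. For $\gamma\in\Delta$ we have $(\tr\gamma)^2=1+\tr\Ad(\gamma)\in F_0$. Let $B_0$ be the $F_0$-span of the elements $(\tr\gamma)\gamma$ with $\gamma\in\Delta$. It contains $1$, it is stable under conjugation by $\Delta$, and it spans $B$ over $F$ by Zariski density. The identity
\[
2\tr(\gamma)\tr(\eta)\tr(\gamma\eta)=\tr(\gamma)^2\tr(\eta)^2+\tr(\gamma\eta)^2-\tr(\gamma\eta^{-1})^2
\]
shows that the trace form takes values in $F_0$ on $B_0$. As this form is nondegenerate on $B$, the space $B_0$ has dimension four over $F_0$. Therefore $\Ad(\Delta)$ lies in $G_0(F_0)$, where $G_0=\mathrm{SO}(B_0\cap B^0)$ is an $F_0$-form of the adjoint group of $G$.

Let $\frakp\in S$ lie over the prime $\frakq$ of $F_0$. The extension $F_\frakp/F_{0,\frakq}$ is unramified. Suppose that it is nontrivial. If $G_0(F_{0,\frakq})$ is compact, then $\Delta$ fixes a vertex. Otherwise $G_0(F_{0,\frakq})\cong\PGL_2(F_{0,\frakq})$, and the tree of this group is a $\Delta$-invariant subtree of valency $N\frakq+1\le\sqrt{N\frakp}+1$.

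Suppose that the extension is trivial. Then there is another prime $\frakp'$ of $F$ over $\frakq$, and $\frakp'\notin S$ because $S$ has only one prime above each $p$. For $\gamma\in\Delta$, the number $(\tr\gamma)^2\in F_0$ is integral at $\frakp'$, hence at $\frakq$, hence at $\frakp$. So $\Delta$ fixes a vertex. In all cases (a) holds.
\end{proof}

From now on we take $L=V^{\kappa}$, where $\kappa>0$ depends only on $n$ and is so small that (c) fails. Until Section~\ref{sec:proofs} we assume that $V$ is large in terms of $n$. Lemma~\ref{lem:good} then gives
\begin{equation}\label{eq:S}
|S|\asymp L/\log L.
\end{equation}

\section{Amplifiers on the tree}\label{sec:amp}
Let $f\in L^2(\Gamma\backslash G_\infty)$ be a Hecke eigenfunction of norm one. For a compactly supported square-integrable function $\psi$ on $G(\A)/K$, put
\[
\langle f,\psi\rangle=\int_{G(\A)}f\overline\psi,\qquad P\psi(y)=\sum_{\gamma\in G(F)}\psi(\gamma y).
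\]
Unfolding and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:bessel}
|\langle f,\psi\rangle|^2\le\|P\psi\|^2=\sum_{\gamma\in G(F)}\langle\psi(\gamma\,\cdot),\psi\rangle.
\end{equation}

Let $\Omega\subset G_\infty$ be the preimage of the unit ball around $x$ in the symmetric space. Let $u\in L^2(G_\infty)$ be supported in $\Omega$, and write $\langle f,u\rangle=\int_{G_\infty}f\overline u$. If $\frakp\in S$ and $b$ is a finitely supported function on the even vertices at $\frakp$, we write $u\otimes b$ for the product of $u$, $b$, and the indicator function of the part of $K$ away from $\frakp$. Since $T_\frakp$ is symmetric and $\tau_\frakp$ is real,
\begin{equation}\label{eq:reproduce}
\langle f,u\otimes b\rangle=\langle f,u\rangle\quad\text{if}\quad\one_{o_\frakp}-b=(T_\frakp-\tau_\frakp)b'
\end{equation}
for some finitely supported $b'$.

\subsection{One prime}
In this subsection we fix $\frakp\in S$ and drop it from the notation. A \emph{depth function} $h$ on the vertices is either the distance to a sparse subtree, or a Busemann function of an end, increasing away from that end. In both cases a vertex has at most one neighbour of smaller depth.

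Let $E$ be the set of neighbours of $o$ of depth $h(o)+1$. Then $|E|\ge q-\sqrt q\ge q/2$. For $j\in\{2,4\}$, let $Z_j$ be the set of vertices at distance $j$ from $o$ that are reached through $E$. They have depth $h(o)+j$, and $|Z_j|=|E|q^{j-1}$.

The vertices at distance two from a point of $Z_2$ are $o$, then $q-1$ points of $Z_2$, and $q^2$ points of $Z_4$. Therefore
\[
(T-\tau)\one_{Z_2}=|E|q\,\one_o+(q-1-\tau)\one_{Z_2}+\one_{Z_4}.
\]
It follows that the function
\begin{equation}\label{eq:b}
b=\frac{(\tau-q+1)\one_{Z_2}-\one_{Z_4}}{|E|q}
\end{equation}
satisfies the condition in \eqref{eq:reproduce}, and that
\begin{equation}\label{eq:bnorm}
\|b\|^2=\frac{(\tau-q+1)^2+q^2}{|E|q}\ll1+\frac{\tau^2}{q^2}.
\end{equation}

\begin{lem}\label{lem:oneprime}
Let $\Sigma_\frakp$ be the set of $\gamma\in\Sigma$ that satisfy $\gamma\Omega\cap\Omega\ne\emptyset$ and fix $o_{\frakp'}$ for all $\frakp'\in S\setminus\{\frakp\}$. Suppose that every element of $\Sigma_\frakp$ preserves the depth function $h$. Then
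\begin{align}
\|P(u\otimes b)\|^2&\ll m(x)\|u\|^2\|b\|^2,\label{eq:diag}\\
\tau^2|\langle f,u\rangle|^2&\ll q^2m(x)\|u\|^2.\label{eq:large}
\end{align}
\end{lem}
\begin{proof}
An element $\gamma$ that contributes to \eqref{eq:bessel} for $\psi=u\otimes b$ maps some $z\in Z_2\cup Z_4$ into $Z_2\cup Z_4$. So it moves $o$ by at most $8$, and it belongs to $\Sigma_\frakp$. Since it preserves $h$, the vertices $z$ and $\gamma z$ lie in the same set $Z_j$. From either of them, $o$ is reached by $j$ steps of decreasing depth, and such steps are unique. Hence $\gamma o=o$, that is, $\gamma\in\Gamma$. Now \eqref{eq:diag} follows from \eqref{eq:m4}.

For \eqref{eq:large} we apply \eqref{eq:bessel} to $\psi=u\otimes T\one_o$, for which $\langle f,\psi\rangle=\tau\langle f,u\rangle$. Again only elements of $\Sigma_\frakp$ contribute. If $\dist(\gamma o,o)=2j$, then $\langle T\one_{\gamma o},T\one_o\rangle$ is $O(q^{2-j})$ for $j\le2$ and zero for $j>2$. By \eqref{eq:m4}, each vertex equals $\gamma o$ for $O(m(x))$ elements $\gamma\in\Sigma_\frakp$.

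It remains to see that $O(q^j)$ vertices at distance $2j$ from $o$ have depth $h(o)$. The path to such a vertex descends for $i$ steps, then makes $2j-2i$ steps inside the sparse subtree, and then ascends for $i$ steps. For a Busemann function only $i=j$ occurs. For each $i$ there are at most $(\sqrt q+1)^{2j-2i}(q+1)^i\ll q^j$ such paths.
\end{proof}

\subsection{Returns that preserve sparse subtrees}
\begin{prop}\label{prop:sparse}
In case \textup{(a)} of Proposition~\ref{prop:returns}, we have
\[|\langle f,u\rangle|^2\ll L^{-1/3}m(x)\|u\|^2.\]
\end{prop}
\begin{proof}
Let $h_\frakp$ be the distance to a $\Delta$-invariant sparse subtree at $\frakp$. Lemma~\ref{lem:oneprime} applies at every $\frakp\in S$. By \eqref{eq:large} we may assume that $|\tau_\frakp|\le L^{1/4}N\frakp$ for all $\frakp\in S$. The functions $b_\frakp$ of \eqref{eq:b} then satisfy $\|b_\frakp\|^2\ll L^{1/2}$.

Apply \eqref{eq:bessel} to $\psi=\sum_{\frakp\in S}u\otimes b_\frakp$. Suppose that $\frakp\ne\frakp'$ and that $\gamma$ maps a point of $\supp(u\otimes b_{\frakp'})$ into $\supp(u\otimes b_\frakp)$. Then $\gamma\in\Sigma$ and $\gamma o_\frakp\in\supp b_\frakp$. This gives $h_\frakp(\gamma o_\frakp)>h_\frakp(o_\frakp)$, which is impossible because $\Delta$ preserves $h_\frakp$. So all cross terms vanish. By \eqref{eq:reproduce} and \eqref{eq:diag},
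\[|S|^2|\langle f,u\rangle|^2\ll|S|\,L^{1/2}m(x)\|u\|^2,\]
and the proposition follows from \eqref{eq:S}.
\end{proof}

\subsection{Returns that fix a cusp}
In case (b) the cross terms need not vanish. They involve only Fourier modes divisible by the primes of the amplifier, a feature that is also central to Soundararajan's treatment of the cusp \cite{Sound}.

\begin{prop}\label{prop:cusp}
Suppose that case \textup{(b)} of Proposition~\ref{prop:returns} holds, that $f$ is cuspidal, and that $u$ is smooth. Let $\mathcal N$ be the $C^{n+2}$-norm of $u(g\,\cdot)$. Then
\[|\langle f,u\rangle|^2\ll L^{-1/3}m(x)\mathcal N^2.\]
\end{prop}
\begin{proof}
Choose coordinates in which $\Delta$ is upper triangular, and write
\[
\nu(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad d(a)=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}.
\]
Let $h_\frakp$ be the Busemann function for which the stabilizer of a vertex $z$ in $\nu(F_\frakp)$ is $\nu(\frakp^{h_\frakp(z)}\calO_{F,\frakp})$. The element $\gamma=\nu(t)d(a)$ adds $2\ord_\frakp(a)$ to $h_\frakp$.

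Put $\Omega'=\nu(F_\infty)\Omega$. If $\gamma\in\Sigma$ and $\gamma\Omega'\cap\Omega'\ne\emptyset$, then $|a|_v\asymp1$ at every archimedean place. Moreover $a$ is a unit outside $S$, and at every $\frakp\in S$ with $\gamma o_\frakp=o_\frakp$. If $\gamma$ moves at most one of the $o_\frakp$, the product formula forces $a\in\calO_F^\times$, since $L$ is large. Thus Lemma~\ref{lem:oneprime} applies, and as before we may assume that $\|b_\frakp\|^2\ll L^{1/2}$ for all $\frakp\in S$.

\emph{The cusp lattice.} Give $F_\infty$ the Euclidean norm $|t|$ equal to the Frobenius norm of $g^{-1}(\nu(t)-1)g$. It is a rescaling of the standard norm in each factor. Let $\Lambda=\{t\in F:\nu(t)\in\Gamma\}$, and let $v_0$ be its covolume. Let $\Lambda^*\subset F$ be its dual under the trace form, with the dual norm. Covering $F_\infty$ by unit balls and using Poisson summation, we get
\begin{equation}\label{eq:poisson}
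\sum_{\xi\in\Lambda^*}(1+|\xi|)^{-n-1}\ll\#\{\xi\in\Lambda^*:|\xi|\le1\}\ll v_0\,m(x).
\end{equation}
For $\frakp\in S$, the closure $\Lambda^*_\frakp$ of $\Lambda^*$ in $F_\frakp$ is a fractional ideal. We write $\frakp\mid\xi$ if $\xi\in\frakp\Lambda_\frakp^*$. We claim that
\begin{equation}\label{eq:omega}
\#\{\frakp\in S:\frakp\mid\xi\}\ll\log L+\log(1+|\xi|)\qquad(0\ne\xi\in\Lambda^*).
\end{equation}
Indeed, a suitable power of the unipotent short word in (b) gives a nonzero $t_1\in\Lambda$ with $|t_1|\le L^C$. The $\calO_F$-module $\{t\in F:\nu(t)\in\calR\}$ contains $\Lambda$ with some index $I'\le I$, so $I't_1\calO_F\subset\Lambda$. Hence $\xi I't_1\frakd$ is a nonzero integral ideal. Its norm is at most $L^C|\xi|^n$, and it is divisible by each $\frakp$ counted in \eqref{eq:omega}. This proves the claim.

\emph{Removing the constant term.} If $\Lambda^*$ has a nonzero vector of length at most $1/L$, put $u'=u$. In this case \eqref{eq:poisson} gives
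\begin{equation}\label{eq:zero}
v_0^{-1}\ll m(x)/L.
\end{equation}
Otherwise, by transference, $\Lambda$ has a fundamental domain $\mathcal F$ inside a ball of radius $O(L)$ around zero, and we put
\[u'=u-\frac1{v_0}\int_{\mathcal F}u(\nu(t)\,\cdot)\,dt.\]
Since $f$ is cuspidal, $\langle f,u'\rangle=\langle f,u\rangle$ in both cases. The support of $u'$ lies in $\Omega'$, and its points $y$ satisfy $\|g^{-1}y\|\ll L$.

Put $\psi_\frakp=u'\otimes b_\frakp$. Only elements of $\Sigma$ contribute to \eqref{eq:bessel} for $\sum_\frakp\psi_\frakp$, and they are upper triangular. Hence
\begin{equation}\label{eq:borelsum}
|S|^2|\langle f,u\rangle|^2\le\sum_{\frakp,\frakp'\in S}\ \sum_{a\in F^\times}\ \sum_{t\in F}\langle\psi_\frakp(\nu(t)d(a)\,\cdot),\psi_{\frakp'}\rangle.
\end{equation}
If $\frakp=\frakp'$, a contributing $a$ is a unit. If $\frakp\ne\frakp'$, comparing depths shows that
\begin{equation}\label{eq:a}
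\ord_\frakp(a)\in\{1,2\},\qquad\ord_{\frakp'}(a)\in\{-1,-2\},
\end{equation}
and $a$ is a unit at all other primes. As $|a|_v\asymp1$ at the archimedean places, $O(1)$ values of $a$ contribute for each pair $(\frakp,\frakp')$.

\emph{Fourier expansion.} Let $\e$ be the standard character of $F\backslash\A$, give $F\backslash\A$ volume one, and put
\[\psi_{\frakp,\xi}(y)=\int_\A\psi_\frakp(\nu(t)y)\e(-\xi t)\,dt\qquad(\xi\in F).\]
With norms taken on $\nu(\A)\backslash G(\A)$, Parseval's identity shows that the sum over $t$ in \eqref{eq:borelsum} has modulus at most
\begin{equation}\label{eq:parseval}
\sum_{\xi\in F}\|\psi_{\frakp,\xi}\|\,\|\psi_{\frakp',a^2\xi}\|.
\end{equation}
Moreover,
\[\|\psi_{\frakp,\xi}\|^2=\int_\A\langle\psi_\frakp(\nu(t)\,\cdot),\psi_\frakp\rangle\,\e(-\xi t)\,dt.\]
An element of $\nu(F_\frakp)$ that fixes $o_\frakp$ leaves $b_\frakp$ invariant. Any other element of $\nu(F_\frakp)$ moves $\supp b_\frakp$ off itself. So the finite part of the integrand is $\|b_\frakp\|^2$ times the indicator function of the closure of $\Lambda$ in $\A_{\mathrm{fin}}$. In particular $\psi_{\frakp,\xi}=0$ unless $\xi\in\Lambda^*$.

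For $0\ne\xi\in\Lambda^*$, replacing $u'$ by $u$ does not change $\psi_{\frakp,\xi}$. If $u'\ne u$, then $\psi_{\frakp,0}=0$. The function $t\mapsto\langle u(\nu(t)\,\cdot),u\rangle$ on $F_\infty$ is supported in $|t|\ll1$, and its derivatives of order at most $n+2$ are $O(\mathcal N^2)$. Integration by parts therefore gives
\begin{equation}\label{eq:mode}
\|\psi_{\frakp,\xi}\|^2\ll L^{1/2}\mathcal N^2v_0^{-1}(1+|\xi|)^{-n-2}\qquad(\xi\in\Lambda^*).
\end{equation}

We now sum up. By \eqref{eq:parseval}, \eqref{eq:mode}, the Cauchy--Schwarz inequality and \eqref{eq:poisson}, the terms with $\frakp=\frakp'$ contribute $O(|S|L^{1/2}\mathcal N^2m(x))$ to \eqref{eq:borelsum}. The terms with $\xi=0$ either vanish or, by \eqref{eq:zero}, contribute $O(|S|^2L^{-1/2}\mathcal N^2m(x))$.

In the remaining terms both $\xi$ and $a^2\xi$ are nonzero elements of $\Lambda^*$. By \eqref{eq:a} we have $\frakp'\mid\xi$ and $\frakp\mid a^2\xi$. Using $2YZ\le Y^2+Z^2$ and then \eqref{eq:omega} and \eqref{eq:poisson}, we bound their contribution by a constant times
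\[
\frac{|S|L^{1/2}\mathcal N^2}{v_0}\sum_{0\ne\xi\in\Lambda^*}\frac{\#\{\frakp\in S:\frakp\mid\xi\}}{(1+|\xi|)^{n+2}}\ll|S|L^{1/2}(\log L)\,\mathcal N^2m(x).
\]
Dividing by $|S|^2$ and using \eqref{eq:S} completes the proof.
\end{proof}

\section{Bounds of Rankin--Selberg $L$-functions}\label{sec:L}
Let $F$ be imaginary quadratic. Let $\pi$ be a cuspidal representation of $\GL_2(\A)$ that is spherical at every place, with Laplace eigenvalue $\lambda$ and with a class group character $\omega$ as central character. Put $\mathcal C=D(2+\lambda)$ and
\[Z(s)=L(s,\pi\times\widetilde\pi)=\zeta_F(s)L(s,\Ad\pi).\]
The following bounds are familiar for a fixed field. We recall why they are uniform in $F$.

\begin{lem}\label{lem:L}
For every $\epsilon>0$ we have $Z(1+\epsilon)\ll\mathcal C^\epsilon$ and $\operatorname{Res}_{s=1}Z(s)\gg\mathcal C^{-\epsilon}$. The second constant is ineffective.
\end{lem}
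\begin{proof}
All $L$-functions below have bounded degree over $\Q$ and conductor $\mathcal C^{O(1)}$. The upper bound is then Li's theorem \cite{Li}.

For the lower bound we use two results of \cite{HL}. By Proposition~1.1 there, it is enough to show that $Z$ has no zero in $(1-c_\epsilon\mathcal C^{-\epsilon},1)$. By the lemma in the appendix, an $L$-function whose logarithm has nonnegative coefficients, and which has a pole of order $k$ at $s=1$, has at most $k$ zeros in $(1-c/\log\mathcal C,1)$.

If $\pi$ is not dihedral, we apply this lemma to the Rankin--Selberg square of $1\boxplus\Ad\pi$, which is
\[\zeta_F(s)^2L(s,\Ad\pi)^3L(s,\operatorname{Sym}^4\pi\otimes\omega^{-2}).\]
Its pole has order two, and its last factor has no pole in $(0,1)$ by \cite{Kim}. So $L(s,\Ad\pi)$ has no zero in $(1-c/\log\mathcal C,1)$. The factor $\zeta_F$ is covered by Siegel's theorem.

If $\pi$ is dihedral, then $Z(s)=\zeta_{F'}(s)L(s,\chi)$, where $F'/F$ is an unramified quadratic extension and $\chi$ is a nontrivial unramified Hecke character of $F'$. By genus theory $F'$ is biquadratic, so Siegel's theorem covers $\zeta_{F'}$. If $\chi^2\ne1$, the Rankin--Selberg square of $1\boxplus\chi\boxplus\overline\chi$ has a triple pole, and it vanishes to order at least four at a real zero of $L(s,\chi)$. So the lemma applies again. If $\chi^2=1$, then $Z$ is the zeta function of a field of degree eight and discriminant $D^4$, and the bound for the residue is the Brauer--Siegel theorem.
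\end{proof}

\section{Sup-norm bounds}\label{sec:proofs}
\subsection{General congruence quotients}
We normalize $f$ to have norm one. If $V$ is bounded in terms of $n$, then \eqref{eq:bessel} with $\psi=u\otimes\one_K$ gives $|\langle f,u\rangle|^2\ll m(x)\|u\|^2$, which is as strong as Propositions~\ref{prop:sparse} and~\ref{prop:cusp}. So their bounds are available for all $V$. Put $\delta=\kappa/6$.

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Since $X$ is compact, $B$ is a division algebra. Thus case (b) does not occur, and $m(x)\ll1$ by Lemma~\ref{lem:unipotent}. Proposition~\ref{prop:sparse} with $u=f\one_\Omega$ gives $\int_\Omega|f|^2\ll V^{-2\delta}$. This implies the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi$ be the spherical function on $G_\infty$ with the same Laplace eigenvalues as $f$. It is real. Let $\chi\ge0$ be a fixed product of smooth radial cutoffs, supported in the unit ball and equal to one near the origin. Define $u$ by
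\[u(gy)=\frac{\chi(y)\varphi(y)}{\int\chi\varphi^2}.\]
The mean value property of joint eigenfunctions gives $\langle f,u\rangle=f(x)$. The standard asymptotics of spherical functions on $\h^2$ and $\h^3$ give $\int\chi\varphi^2\asymp\beta(f)^{-2}$. Hence $\|u\|\ll\beta(f)$, and the $C^{n+2}$-norm of $u(g\,\cdot)$ is $O(\beta(f)^A)$ for some $A$ depending on $n$.

Part (1) now follows from Proposition~\ref{prop:sparse} and Lemma~\ref{lem:unipotent}. Part (2) follows from Propositions~\ref{prop:returns}, \ref{prop:sparse} and~\ref{prop:cusp}.
\end{proof}

\subsection{Bianchi groups}
\begin{proof}[Proof of Theorem~\ref{thm:bianchi}]
Let $f\ne0$ be the restriction of the adelic eigenform $\Phi$. Then $f$ is a Hecke--Maass cusp form in our sense, and $V\asymp D^{3/2}$. Theorem~\ref{thm:main}(2) gives the required bound wherever $m(x)\le C$. It remains to treat the points at which Lemma~\ref{lem:unipotent} provides a unipotent element $\gamma$.

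Conjugate $\gamma$ to $\nu(t)$ by an element of $\GL_2(F)$, and apply the Iwasawa decomposition to the corresponding translate of $g$. We obtain
\[|f(x)|=\left|\Phi\begin{pmatrix}y&z\\0&1\end{pmatrix}\right|,\qquad z\in\A,\quad y\in\A^\times,\]
with $|t/y|_v\le1$ at every place. By the product formula, $Y=|y|_\A\ge1$.

Let $\lambda(\frakn)$ be the unitarily normalized Hecke eigenvalues of $\Phi$. After scaling $\Phi$, its Whittaker expansion is
\[
\Phi\begin{pmatrix}y&z\\0&1\end{pmatrix}=\sum_{\alpha\in F^\times}\frac{\lambda(\frakn_\alpha)}{N(\frakn_\alpha)^{1/2}}W(\alpha y_\infty)\e(\alpha z),\qquad\frakn_\alpha=\alpha y_{\mathrm{fin}}\frakd,
\]
where only integral ideals $\frakn_\alpha$ contribute. Here $W(w)$ is the multiple of $|w|K_{i\rho}(4\pi|w|)$, with $\lambda=1+\rho^2$, that has norm one in $L^2(\C^\times)$. Since $\lambda\ge3/4$ by \cite{GJ}, it satisfies $W(w)\ll\beta(f)^{A}(1+|w|)^{-3}$ for an absolute constant $A$, which we allow to increase below.

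Let $\mathcal M$ be the mean value of $|\Phi|^2$ on $\PGL_2(F)\backslash\PGL_2(\A)$, and let $h_F\ll D^{1/2+\epsilon}$ be the class number. The Rankin--Selberg method and Lemma~\ref{lem:L} give
\begin{equation}\label{eq:mean}
\mathcal M\asymp h_F^{-1}\operatorname{Res}_{s=1}Z(s)\gg D^{-1/2}\mathcal C^{-\epsilon}.
\end{equation}

We compare $\mathcal M$ with the norm of $f$. The connected components of the adelic quotient of level one are indexed by the class group modulo squares, and they have equal volumes. Let $\chi$ be a quadratic class group character. By multiplicity one, $\chi(\det)\Phi$ is either orthogonal to $\Phi$ or a multiple of $\Phi$. In the latter case it equals $\Phi$, since $f\ne0$. Thus $\int|\Phi|^2\chi(\det)\ge0$ for every such $\chi$. Summing over $\chi$, we find that the mean of $|\Phi|^2$ on the principal component is at least $\mathcal M$. Since $X$ is a finite cover of that component, \eqref{eq:mean} gives
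\begin{equation}\label{eq:fnorm}
\|f\|_2^2\gg D^{3/2}\mathcal M\gg D\,\mathcal C^{-\epsilon}.
\end{equation}

Finally we bound the Whittaker expansion. We have $|\alpha y_\infty|^2=N(\frakn_\alpha)Y/D$. The points $\alpha y_\infty$ with $\frakn_\alpha$ integral are the nonzero points of a lattice in $\C$. This lattice has covolume $\asymp YD^{-1/2}$ and minimal length at least $(Y/D)^{1/2}$. Since $Y\ge1$, it has $O(D^{1/2})$ points in any unit disc. Each ideal occurs as $\frakn_\alpha$ at most six times. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:L},
\begin{align*}
|f(x)|^2&\ll\beta(f)^{A}\sum_{\frakn}\frac{|\lambda(\frakn)|^2}{N\frakn}\Bigl(1+\frac{N\frakn}{D}\Bigr)^{-3/2}\sum_{\alpha}(1+|\alpha y_\infty|)^{-3}\\
&\ll\beta(f)^{A}D^{\epsilon}Z(1+\epsilon)D^{1/2}\ll\beta(f)^{A}D^{1/2}\mathcal C^{2\epsilon}.
\end{align*}
Together with \eqref{eq:fnorm}, this gives $|f(x)|\ll\beta(f)^{A}D^{-1/5}\|f\|_2$ at all the remaining points, and the theorem follows.
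\end{proof}

\end{document}
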